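\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pj}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\proof}{\noindent{\bf Proof }\ }
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}

\begin{document}
\title{Brody Curves in Logarithmic Manifolds\\ of Irregularity $n-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and results}

We begin with the terminology. A log manifold $(\bar X,D)$ consists of a connected projective manifold $\bar X$ of dimension $n$ and a simple normal crossing divisor $D$. We put $X=\bar X\setminus D$. The log irregularity is $\bar q_X=h^0(\bar X,\Omega^1_{\bar X}(\log D))$, and the pair is of log general type if $K_{\bar X}+D$ is big. An entire curve $f:\C\to X$ is algebraically degenerate if its image is not Zariski dense. It is a Brody curve if $f'$ is bounded for a hermitian metric on $\bar X$.

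Dethloff and Lu \cite{DL} proved that Brody curves are algebraically degenerate when $(\bar X,D)$ is of log general type and $n=\bar q_X=2$. Their theorem has since been extended in two directions.

\begin{theo}[\cite{No,NWY,CDY,GHX}]\label{known}
Let $(\bar X,D)$ be of log general type. If $\bar q_X\ge n$, or if $n=2$, then every entire curve in $X$ is algebraically degenerate.
\end{theo}

For $\bar q_X\ge n$ this combines Noguchi's log Bloch theorem with results of Noguchi--Winkelmann--Yamanoi and Cadorel--Deng--Yamanoi. The case $n=2$ is a recent theorem of Guo--Hou--Xie. The first range left open is thus $n\ge3$, $\bar q_X=n-1$. Its basic example is the complement of $n$ hypersurface sections in a regular projective manifold. Our Main Theorem settles the Brody problem for such complements in every dimension.

\begin{theo}\label{main}
Let $\bar X\subset\Pj^N$ be a connected projective manifold of dimension $n\ge2$. Let $F_1,\dots,F_n$ be forms of degrees $d_j\ge1$ whose divisors $D_j$ on $\bar X$ are smooth and form a simple normal crossing divisor $D=D_1+\dots+D_n$. Assume that $(\bar X,D)$ is of log general type. Then every Brody curve $f:\C\to X$ is algebraically degenerate.

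More precisely, there is a proper algebraic subset $Z\subset\bar X$, independent of $f$, such that either $f(\C)\subset Z$, or $\prod_jF_j^{a_j}$ is constant along $f$ for some nonzero $a\in\mathbb Z^n$ with $\sum a_jd_j=0$.
\end{theo}

There is no genericity assumption, and no condition on the degrees other than log general type. For a simple normal crossing hypersurface of $\Pj^n$ with at least $n$ components we obtain an exact criterion: all Brody curves in the complement are degenerate if and only if the degree is at least $n+2$ (Corollary~\ref{pn}). This covers, for instance, two planes and a cubic surface in $\Pj^3$. The corresponding statement was proved for three components in $\Pj^2$ in \cite{DL}, after \cite{DSW,BD}, and for $n+1$ components in $\Pj^n$ in \cite{NWY}. Results that allow fewer components in higher dimension, such as \cite{Da,GHX2}, require a generic divisor of larger degree.

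The proof rests on a second theorem, which needs no growth hypothesis. Let $V\subset\C^{N+1}\setminus\{0\}$ be the cone over $\bar X$. For $I\subset\{1,\dots,n\}$ put
$$T_I=\{c\in\C^n:\ c_j\ne0\iff j\in I\}.$$

\begin{theo}\label{real}
Keep the hypotheses of Theorem~\ref{main}. Let $|I|\ge2$, and let $\alpha_j$, $j\in I$, be real numbers linearly independent over $\Q$. For $c\in T_I$ define $\gamma_c:\C\to T_I$ by $\gamma_c(z)_j=c_je^{id_j\alpha_jz}$, $j\in I$. Let $\cS$ be the space of pairs $(c,\varphi)$, where $c\in T_I$ and $\varphi:\C\to V$ is holomorphic with
$$(F_1,\dots,F_n)\circ\varphi=\gamma_c ,$$
with the topology of locally uniform convergence. Then $\cS$ is empty or is a finite unramified covering of $T_I$. On each component of $\cS$, which is an algebraic torus, the map $(c,\varphi)\mapsto\varphi(0)$ is given by Laurent polynomials. In particular, each $\varphi$ is a finite sum $\sum v_\beta e^{i\beta z}$ with $\beta\in\R$ and $v_\beta\in\C^{N+1}$.
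\end{theo}

One expects degeneracy of all entire curves on all pairs of log general type with $\bar q_X\ge n-1$. We do not prove this. Both the Brody condition and the form of $D$ are used below.

Let us describe the method. The forms $F_j$ fibre $V$ into hyperbolic curves, and a Brody curve lifts to a section over a translated one-parameter subgroup of $(\C^*)^n$. The difference of two nearby sections is almost tangent to the fibres. Since $K_{\bar X}+D$ is positive, the tangent direction of the fibres sweeps out more area than the section itself. Hence the indicator diagram of the difference must have a long edge (Proposition~\ref{edge}). For real frequencies this makes sections rigid and gives Theorem~\ref{real}. For complex frequencies we apply Theorem~\ref{real} along finitely many rays. We then show that the singularities of the Borel transform, other than poles, would span a convex set of larger perimeter than a polygon containing them.

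The reduction to exponentials of polynomials follows \cite{DSW,BD,DL}; compare also Eremenko \cite{Er} for Brody curves omitting hyperplanes. A comparison of nearby curves is central in \cite{GHX} as well, where it takes place on a foliated jet space. Our rigidity statement is akin to Szeg\H o's theorem on sequences with finitely many values (see \cite{BSW}). Lemma~\ref{thin}(b) is an elementary form of the codimension two estimate of \cite{NWY2}, and subsection 3.4 uses the Lyapunov--Schmidt reduction.

\section{Some Preliminaries}

The hypotheses of Theorem~\ref{main} are in force throughout. We write $z=x+iy$. The letter $C$ denotes constants that may change from line to line.

\subsection{A fibration of the cone}

Let $H$ be the hyperplane bundle and $\omega$ the Fubini--Study form for which lines have area one. We have $K_{\bar X}+D=K_{\bar X}+dH$ with $d\ge n$. The bundle $K_{\bar X}+nH$ is ample unless $(\bar X,H)$ is a linear space, a quadric or a scroll over a curve \cite[\S7.2]{BS}. Checking these cases directly, one sees that $K_{\bar X}+D$, being big, is ample. Fix a metric on it and $\kappa>0$ with
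\begin{equation}\label{kappa}
c_1(K_{\bar X}+D)\ge4\kappa\,\omega\quad\text{on }\bar X .
\end{equation}

Let $F_{n+1},\dots,F_r$ generate the homogeneous ideal of $\bar X$, and put $F=(F_1,\dots,F_r)$. Then $F$ maps $V$ to $\C^n=\C^n\times\{0\}$. Critical points and values refer to this map $V\to\C^n$. Homogeneity gives
\begin{equation}\label{low}
\log|v|\ge\max_{j\le n}d_j^{-1}\log|F_j(v)|-C .
\end{equation}
Contracting $\bigwedge^{n+1}T_V$ with $dF_1\wedge\dots\wedge dF_n$ gives a vector $J$ of $N+1$ sections of $K_{\bar X}+D+H$. It vanishes exactly at the images of the critical points. At any other point, $[J]\in\Pj^N$ is the kernel of $dF$.

We call the points of $D_1\cap\dots\cap D_n$ the \emph{base points}. By transversality, $J\ne0$ there. For $c\ne0$, the closure of the fibre $V_c$ in $\Pj^{N+1}=\C^{N+1}\cup\Pj^N$ is cut out on the projective cone by the equations $F_j=c_jt^{d_j}$. It meets the hyperplane at infinity transversally in the base points. So the critical values form a closed algebraic subset of $\C^n\setminus\{0\}$. By transversality and Euler's identity, this subset misses the coordinate axes.

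If $c\ne0$ is a regular value, adjunction shows that the log canonical bundle of $V_c$ is the pullback of $K_{\bar X}+D$ by a finite map. Hence every component of $V_c$ is hyperbolic.

Represent a base point by a vector $p$, and choose a linear form $s$ with $s(p)=1$. The $F_j$, $j\le n$, are local coordinates on $V\cap\{s=1\}$ at $p$. So the branch of $V_c$ at this base point has an expansion
\begin{equation}\label{branch}
v=sp+\sum_{l\ge0}\Xi_l(c)\,s^{-l},
\end{equation}
with polynomial maps $\Xi_l$. It converges for large $|s|$, locally uniformly in $c$. Put
$$\Lambda_p=\{c\neq0:\ \Xi_l(c)=0\text{ for all }l\ge1\}.$$
For $c\in\Lambda_p$ the fibre contains a line, so $c$ is a critical value.

\begin{lemma}\label{normal}
{\rm(a)} Let $A\subset\C^n\setminus\{0\}$ be a compact set of regular values. The holomorphic maps from a domain to $F^{-1}(A)$ form a normal family of maps to $\Pj^{N+1}$. Each limit takes values in $V$ or is a constant base point.

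\noindent{\rm(b)} There are $\varepsilon_0\in(0,1)$ and $C$ with the following property. Call $j\le n$ \emph{dominant} at $v\in V$ if $F_j(v)\ne0$ and $|F_k(v)|^{1/d_k}\le\varepsilon_0|F_j(v)|^{1/d_j}$ for all $k\ne j$. At such a point $\|J([v])\|\ge1/C$. If $j$ is dominant along a holomorphic map $\varphi$ on the disc $B(z,\rho)$, then $|[\varphi]'(z)|\le C/\rho$.
\end{lemma}

\proof If (a) failed, Zalcman rescaling would give a nonconstant entire curve in the closure of some $V_c$, $c\in A$. By Hurwitz' theorem it would avoid infinity, which contradicts hyperbolicity. The assertion on limits also follows from Hurwitz' theorem.

For (b), choose $\varepsilon_0$ so that the sets $A_j=\{c_j=1,\ |c_k|\le\varepsilon_0^{d_k}\text{ for }k\ne j\}$ consist of regular values. The closure of the image of $F^{-1}(A_j)$ in $\bar X$ only adds base points, so $J$ does not vanish on it. Finally, apply (a) to $\varphi/F_j(\varphi)^{1/d_j}$ and project to $\Pj^N$. \qed

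\subsection{Functions of exponential type}

For a holomorphic vector function $\xi\not\equiv0$ let $m_\xi=\frac1{2\pi}\Delta\log|\xi|$. This measure is $[\xi]^*\omega$ plus the divisor of common zeros of the components.

We use the following classical facts, for which see \cite{Le}. Let $\xi\not\equiv0$ be entire of exponential type. Its Borel transform $\hat\xi(\zeta)$ is the analytic continuation of $\int_0^\infty\xi(x)e^{-\zeta x}dx$. The \emph{diagram} $K(\xi)$ is the smallest compact convex set outside which $\hat\xi$ is holomorphic. For a compact convex set $K$ put $h_K(z)=\max_{\zeta\in K}\re(\zeta z)$. By P\'olya's theorem,
$$h_{K(\xi)}(z)=\limsup_{t\to\infty}t^{-1}\log|\xi(tz)|,\qquad \log|\xi(z)|\le h_{K(\xi)}(z)+o(|z|).$$
We call $\lev\xi=h_{K(\xi)}(1)$ the \emph{level} of $\xi$. The level of a product is at most the sum of the levels.

\begin{itemize}
\item[(E1)] Multiplication by $e^{\lambda z}$ shifts $\hat\xi$ by $\lambda$. The transform $\hat\xi$ is rational if and only if $\xi$ is an exponential polynomial, that is, a finite sum of terms $vz^le^{\lambda z}$.
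\item[(E2)] If $\xi$ is bounded on $\R$, then $K(\xi)$ is a segment of $i\R$, and $|\xi|\le e^{h_{K(\xi)}}\sup_\R|\xi|$.
\item[(E3)] If $\xi$ is bounded on $\R_+$ and $\xi(x)e^{-i\beta x}$ has a nonzero mean value there, then $i\beta\in K(\xi)$. Indeed, $\varepsilon\hat\xi(i\beta+\varepsilon)$ tends to this mean value.
\item[(E4)] (Minimum modulus theorem.) Let $g$ be holomorphic on $B(0,6R)$, with $g(0)=1$ and $\log|g|\le M$, and let $\eta>0$. Then $\log|g|\ge-C_\eta M$ on $B(0,R)$ outside discs whose radii have sum at most $\eta R$.
\end{itemize}

\subsection{A subset of codimension two}

Fix $I$ and $(\alpha_j)$ as in Theorem~\ref{real}. The set $V_I=F^{-1}(T_I)$ is smooth. A point of $V_I$ is critical exactly when it is critical for $V_I\to T_I$. Let $\delta_0$ be a reduced Laurent polynomial on $T_I$ vanishing at all critical values. Put $\delta_1=\sum_{j\in I}d_j\alpha_jc_j\,\partial\delta_0/\partial c_j$, so that $(\delta_0\circ\gamma_c)'=i\,\delta_1\circ\gamma_c$.

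The monomials are eigenvectors of this derivation with distinct eigenvalues. Hence $\delta_0$ and $\delta_1$ have no common factor. Partition the critical locus in $V_I$ into smooth subvarieties on which $F$ has constant rank. Let $\Sigma\subset T_I$ be the union of
\begin{itemize}
\item the set $\{\delta_0=\delta_1=0\}$,
\item the closures of the images of the pieces of rank at most $|I|-2$,
\item the components of codimension at least two of the sets $\Lambda_p\cap T_I$.
\end{itemize}
Then $\Sigma$ has codimension at least two in $T_I$.

\begin{lemma}\label{thin}
{\rm(a)} If $(c,\varphi)\in\cS$ and $J([\varphi(z)])=0$, then $\gamma_c(z)\in\Sigma$.

\noindent{\rm(b)} The number of $z$ with $|x|\le L$ and $\gamma_c(z)\in\Sigma$ is $o(L)$ as $L\to\infty$, uniformly in $c$.
\end{lemma}

\proof (a) Suppose $\gamma_c(z)\notin\Sigma$. Then $\varphi(z)$ lies on a piece of rank $|I|-1$. The image of $d(F|_{V_I})$ at $\varphi(z)$ is therefore the tangent hyperplane of $\{\delta_0=0\}$. It contains $\gamma_c'(z)$, so $\delta_0$ and $\delta_1$ both vanish at $\gamma_c(z)$, a contradiction.

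(b) Fix $\varepsilon>0$. The frequencies $\sum a_jd_j\alpha_j$ of the monomials $c^a$ with $0\le a_j<R$ lie in an interval of length $O(R)$. So some interval of length $\varepsilon$ contains at least $C^{-1}\varepsilon R^{|I|-1}$ of them. The restrictions of all these monomials to $\Sigma$ span a space of dimension $O(R^{|I|-2})$. Hence there is a polynomial $g\ne0$ vanishing on $\Sigma$ whose frequencies lie in an interval of length $\varepsilon$. If $g$ has $q$ terms, the exponential sum $g\circ\gamma_c$ has at most $\varepsilon L/\pi+q$ zeros with $|x|\le L$, by the classical count in \cite[Part III]{PS}. \qed

\section{Proof of Theorem \ref{real}}

Translations of $z$ act on $\cS$ and cover the flow $c\mapsto\gamma_c(z)$. Let $A\subset T_I$ be a compact set invariant under $(S^1)^I$, and let $\cS_A$ be the part of $\cS$ over $A$. It is invariant under real translations. Constants in this section may depend on $A$.

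\subsection{Degeneration to a base point}

\begin{lemma}\label{degen}
Let $(c_k,\varphi_k)\in\cS$ with $c_k\to c\in T_I$. Let $\Omega$ be the set of $z$ for which $\gamma_c(z)$ is a regular value. After passing to a subsequence, either $\varphi_k$ converges locally uniformly on $\C$, or the following hold:
\begin{itemize}
\item $|\varphi_k|\to\infty$ locally uniformly on $\Omega$;
\item $m_{\varphi_k}$ converges weakly to a sum of point masses, located at points $z$ with $\gamma_c(z)\in\Sigma$, each of mass at most $m_0$.
\end{itemize}
Here $m_0$ does not depend on the sequence.
\end{lemma}

\proof The complement of $\Omega$ is discrete. By Lemma~\ref{normal}(a), we may assume that $\varphi_k$ converges on $\Omega$ as a map to $\Pj^{N+1}$. If the limit is finite, the maximum principle gives the first alternative. Otherwise the limit is a base point $p$, and $m_{\varphi_k}\to0$ on $\Omega$.

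Let $U$ be a small disc about $z_0\notin\Omega$. With the notation of (\ref{branch}), put
$$s_k=s(\varphi_k),\qquad \xi_k=\varphi_k-s_kp-\Xi_0(\gamma_{c_k}).$$
Let $l\ge1$ be minimal with $\Xi_l\not\equiv0$ on $T_I$. It exists because a general fibre contains no line. By (\ref{branch}), $\xi_k\to0$ and $s_k^l\xi_k\to\Xi_l(\gamma_c)$ on $\partial U$, hence on $U$.

So for large $k$ the number $m$ of zeros of $s_k$ in $U$ is at most the order at $z_0$ of a nonzero component of $\Xi_l(\gamma_c)$. This order is less than the number of monomials in that component, which gives $m_0$. We may assume $m$ independent of $k$. Since $\log(|\varphi_k|/|s_k|)$ tends smoothly to a constant near $\partial U$, we have $m_{\varphi_k}(U)\to m$.

It remains to exclude the case $m\ge1$ and $b:=\gamma_c(z_0)\notin\Sigma$. For fixed $R$, the sets $U_k=\{z\in U:|s_k|<R\}$ shrink to $z_0$, and $s_k:U_k\to B(0,R)$ is proper of degree $m$. On $\bar U_k$ we have $\varphi_k=s_kp+\Xi_0(b)+o(1)$. Thus $V_b$ contains the line $\ell=\C p+\Xi_0(b)$, and $b\in\Lambda_p$.

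As $b\notin\Sigma$, the set $\Lambda_p\cap T_I$ coincides near $b$ with the smooth hypersurface $\{\delta_0=0\}$, and $\delta_0\circ\gamma_c$ has a simple zero at $z_0$. The lines $\C p+\Xi_0(b')$, for $b'$ on this hypersurface near $b$, sweep out a smooth hypersurface of $V_I$. Let $w$ be a defining function for it near the closed disc $\ell\cap\{|s|\le R\}$, and write $\delta_0\circ F=ww'$.

Complete $\delta_0$ to local coordinates $(b'',\delta_0)$ on $T_I$. Then $(s,b''\circ F,w)$ are local coordinates on $V_I$ along the disc, in which $F=(b'',ww')$. So, along $\ell$, the vector $J$ is a unit times $w'p$. The line $\ell$ projects to a projective line $\bar\ell\subset\bar X$, and $J\ne0$ at its point $[p]$. For large $R$, the function $w'$ therefore has
$$(K_{\bar X}+D+H)\cdot\bar\ell\ \ge\ 2$$
zeros on the disc, counted with multiplicity, and none on its boundary. By Rouch\'e's theorem, $w'(\varphi_k)$ has at least $2m$ zeros in $U_k$. They are all zeros of $\delta_0\circ\gamma_{c_k}$, which has only one zero near $z_0$. This is a contradiction. \qed

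\subsection{Compactness}

\begin{prop}\label{compact}
The space $\cS_A$ is compact. There are continuous real functions $\sigma_+,\sigma_-$ on $\cS_A$, invariant under real translations, such that
\begin{equation}\label{growth}
\sigma_\pm|y|-C\log(2+|y|)\le\log|\varphi(z)|\le\sigma_\pm|y|+C\qquad(\pm y\ge0).
\end{equation}
Moreover $\sigma:=\sigma_++\sigma_-\ge\sigma_0:=\max\alpha_j-\min\alpha_j>0$. In particular, $K(\varphi)$ is a segment of $i\R$ of length $\sigma(\varphi)$.
\end{prop}

\proof Put $u=\log|\varphi|$. For large $y$ the index with the least $\alpha_j$ is dominant, and for large $-y$ the index with the greatest one is dominant. By Lemma~\ref{normal}(b), there is $y_1\ge1$ such that for $|y|\ge y_1$ all values $\gamma_c(z)$ are regular and
\begin{equation}\label{tail}
m_\varphi\le Cy^{-2}\,dx\,dy .
\end{equation}
By Lemma~\ref{degen}, the mass of $m_\varphi$ on unit squares is uniformly bounded. So $m_\varphi(B(0,R))=O(R)$. Jensen's formula and (\ref{low}) now show that $\varphi$ is of exponential type.

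Let $G$ be the Green potential of $m_\varphi$ on the half-plane $y>y_1$. By (\ref{tail}),
$$0\le G(z)\le C\int_{y_1}^\infty\min(y,t)\,t^{-2}dt\le C\log(2+y).$$
By (\ref{low}), the harmonic function $u+G+y\min\alpha_j+C$ is positive. Its Herglotz representation gives
\begin{equation}\label{herg}
u=a(y-y_1)-y\min\alpha_j+\mathcal P-G-C,
\end{equation}
where $a\ge0$ and $\mathcal P$ is the Poisson integral of a positive measure. Put $\sigma_+=a-\min\alpha_j$, and define $\sigma_-\ge\max\alpha_j$ in the same way from the lower half-plane. Then $u(Rz)/R\to\sigma_\pm|y|$ off the real axis, and hence in $L^1_{\rm loc}(\C)$. So $m_\varphi$ has linear density $\sigma/2\pi\ge\sigma_0/2\pi$ along each real half-axis.

By Lemma~\ref{degen}, Lemma~\ref{thin}(b) and (\ref{tail}), we can choose first $L$ and then $M$ so that on $\cS_A$
$$|\varphi(x_0+iy_1)|\ge M\quad\Longrightarrow\quad m_\varphi(\{|x-x_0|\le L\})\le\sigma_0L/2\pi .$$
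This is half the least possible density. Consequently no $\varphi$ satisfies $|\varphi|\ge M$ on a half-line of $\{y=y_1\}$.

Suppose that a sequence in $\cS_A$ has no convergent subsequence. By Lemma~\ref{degen}, we may assume that $|\varphi_k|>M$ on maximal intervals of $\{y=y_1\}$ whose lengths tend to infinity. These intervals are bounded, by the last paragraph. Translate the right endpoint to $iy_1$. Then $|\varphi_k(iy_1)|=M$, so Lemma~\ref{degen} gives a convergent subsequence. Its limit has $|\varphi|\ge M$ on a half-line, which is impossible. Thus $\cS_A$ is compact.

By translation invariance, the $\varphi$ are uniformly bounded on $\R$. The upper bound in (\ref{growth}) follows from (E2) and (\ref{herg}). Evaluating (\ref{herg}) at $2iy_1$ bounds $a$ uniformly. The lower bound then follows from (\ref{herg}) and (\ref{low}). The continuity and invariance of $\sigma_\pm$ follow from (\ref{growth}). \qed

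\subsection{Functions almost tangent to the fibres}

Let $B_L=\{|x|<L,\ |y|<L\}$.

\begin{lemma}\label{box}
There are $L,\delta>0$ with the following property. Let $(c,\varphi)\in\cS_A$, and let $\xi:B_L\to\C^{N+1}$ be holomorphic and not identically zero. Suppose that $|dF(\varphi)\xi|\le2\delta|\xi|$ outside a set of area at most $\delta$. Then
$$m_\xi(B_L)\ge(1+2\kappa)\,\sigma(\varphi)L/\pi .$$
\end{lemma}

\proof Put $f=[\varphi]$, and let $E$ be the divisor of common zeros of $J\circ f$. By the Poincar\'e--Lelong formula and (\ref{kappa}),
$$[J\circ f]^*\omega\ \ge\ (1+4\kappa)\,m_\varphi+\tfrac1{2\pi}\Delta\log\|J\circ f\|-E .$$
Integrate this against $\chi(z/L)$, where $0\le\chi\le1$ is smooth with compact support in $B_1$ and $\int_\R\chi(x)dx$ is close to $2$.

By (\ref{growth}), the integral of $m_\varphi$ is $\frac{\sigma L}{2\pi}\int_\R\chi(x)dx+O(\log L)$. The function $\log\|J\circ f\|$ is bounded outside a fixed strip, by Lemma~\ref{normal}(b). Since $\cS_A$ is compact, its $L^1$ norms on unit squares are uniformly bounded. So the second term contributes $O(1)$. Compactness also bounds the multiplicities of $E$, so the third term contributes $o(L)$ by Lemma~\ref{thin}. We can therefore fix $L$ such that
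$$\int_{B_L}[J\circ f]^*\omega\ge(1+3\kappa)\,\sigma(\varphi)L/\pi\qquad\text{on }\cS_A .$$

Suppose the assertion fails for $\delta_k\to0$, $\varphi_k\to\varphi$ and functions $\xi_k$. Off a discrete set, the kernel of $dF(\varphi)$ is $[J\circ f]$. Hence $[\xi_k]\to[J\circ f]$ in measure. The maps $[\xi_k]$ have bounded area, so a subsequence converges locally uniformly off a finite set. Lower semicontinuity of area now contradicts the last inequality. \qed

\begin{prop}\label{edge}
Let $L,\delta$ be as in Lemma~\ref{box}, and let $(c,\varphi)\in\cS_A$. Let $\xi:\C\to\C^{N+1}$ be of exponential type with $\lev\xi=0$. Suppose that, for some $\beta>0$,
$$|dF(\varphi)\xi|\le\delta|\xi|+e^{-\beta x}\qquad\text{for }|y|\le L\text{ and all large }x .$$
Then the segment $K(\xi)\cap i\R$ has length at least $(1+2\kappa)\sigma(\varphi)$. The symmetric statement holds for the negative half-axis.
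\end{prop}

\proof Let $E=K(\xi)\cap i\R$ have length $|E|$. Then $h_{K(\xi)}(1+w)=h_E(w)+o(|w|)$ as $w\to0$. Choose $x_k\to\infty$ with $\log|\xi(x_k)|=o(x_k)$. Choose small positive numbers $\varepsilon$, $\eta$, $\theta$ in this order, and put $R=\theta x_k$. For large $k$,
$$\log|\xi(x_k)|\ge-\varepsilon R,\qquad \log|\xi(x_k+w)|\le h_E(w)+\varepsilon R\quad(|w|\le6R).$$
Jensen's formula gives
\begin{equation}\label{jensen}
\int_0^Rm_\xi(B(x_k,t))\frac{dt}t\le\frac{|E|R}\pi+2\varepsilon R .
\end{equation}

Apply (E4) to a component of $\xi$ that is largest at $x_k$. We get $\log|\xi|\ge-C_\eta R$ on $B(x_k,R)$ outside discs whose radii have sum at most $\eta R$. Here $C_\eta$ does not depend on $\theta$. Take $\theta<1/2$ with $C_\eta\theta<\beta/4$. Then, for large $k$, we have $|dF(\varphi)\xi|\le2\delta|\xi|$ on $B(x_k,R)\cap\{|y|\le L\}$ outside these discs.

The discs meet the strip in area at most $4L\eta R$. Tile the strip by real translates of $B_L$. Lemma~\ref{box} applies to all but $4L\eta R/\delta$ of the tiles contained in $B(x_k,R)$. Hence
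$$m_\xi(B(x_k,t))\ge(1+2\kappa)\sigma t/\pi-C\eta R-C\qquad(\varepsilon R\le t\le R).$$
Insert this in (\ref{jensen}), divide by $R$ and let $k\to\infty$. The resulting inequality does not involve $\theta$. Letting $\eta\to0$ and then $\varepsilon\to0$ gives $|E|\ge(1+2\kappa)\sigma$. \qed

\subsection{End of the proof of Theorem \ref{real}}

\noindent{\bf Step 1.} \emph{If $(c_k,\varphi_k)\to(c,\varphi)$ in $\cS_A$, then $\varphi_k\to\varphi$ uniformly on $\R$.}

Suppose not. Along a subsequence, and for any sufficiently small $\varepsilon>0$, there is a real $x_k$ of least modulus with
$$\max_{|y|\le L}|\varphi_k-\varphi|(x_k+iy)=\varepsilon ,$$
and $|x_k|\to\infty$. Translate by $x_k$ and pass to a subsequence. We obtain two elements $(c',\psi_1)$ and $(c',\psi_2)$ of $\cS_A$ over the same point $c'$, both with diagram $K(\varphi)$. Their difference $\xi$ is nonzero, and $|\xi|\le\varepsilon$ on a half-strip $|y|\le L$.

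Since $F(\psi_1)=F(\psi_2)$, we have $|dF(\psi_1)\xi|\le C|\xi|^2\le\delta|\xi|$ there if $\varepsilon$ is small. But $K(\xi)\subset K(\varphi)$, which contradicts Proposition~\ref{edge}.

\medskip\noindent{\bf Step 2.} \emph{Locally, $\cS$ projects homeomorphically onto an analytic subset of an open set of $T_I$.}

Fix $(c_0,\varphi_0)\in\cS$. Lengthen the segment $K(\varphi_0)$ by $\kappa\sigma(\varphi_0)/2$ at each end. Let $\mathcal B$ be the Banach space of $\C^{N+1}$-valued functions of exponential type that are bounded on $\R$ and have diagram in this segment. Restriction to $\R$ makes it a closed subspace of $\ell^\infty(\R,\C^{N+1})$.

The operator $\xi\mapsto dF(\varphi_0)\xi$ from $\mathcal B$ to $\ell^\infty(\R,\C^r)$ is bounded below. Otherwise, take unit vectors $\xi_k$ whose images tend to zero, and translate to points where $|\xi_k|\ge1/2$. By (E2) and Proposition~\ref{compact}, we obtain $0\ne\xi\in\mathcal B$ and $(c',\psi)\in\cS$ with $\sigma(\psi)=\sigma(\varphi_0)$ and $dF(\psi)\xi=0$. This contradicts Proposition~\ref{edge}.

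Apply the Hahn--Banach theorem to each coordinate of each evaluation $\xi\mapsto\xi(x)$, viewed as a functional on the image of the operator. This gives a bounded linear map
$$\Lambda:\ell^\infty(\R,\C^r)\to\ell^\infty(\R,\C^{N+1}),\qquad \Lambda(dF(\varphi_0)\xi)=\xi\quad(\xi\in\mathcal B).$$
By the implicit function theorem, the equation
$$\xi=\Lambda\bigl(dF(\varphi_0)\xi-F(\varphi_0+\xi)+\gamma_c\bigr)$$
has a unique small solution $\xi(c)\in\ell^\infty(\R,\C^{N+1})$, holomorphic for $c$ in a ball $U$ about $c_0$. The set
$$U'=\{c\in U:\ \xi(c)\in\mathcal B,\ F(\varphi_0+\xi(c))=\gamma_c\}$$
is the zero set of a holomorphic map to a Banach space, so it is analytic.

For $c\in U'$ we have $(c,\varphi_0+\xi(c))\in\cS$. Conversely, let $(c,\varphi)\in\cS$ be close to $(c_0,\varphi_0)$. Then $\varphi-\varphi_0$ lies in $\mathcal B$ by continuity of $\sigma_\pm$, and it is small by Step~1. So it equals $\xi(c)$, and $c\in U'$.

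\medskip\noindent{\bf Step 3.} \emph{The map $\cS\to T_I$ is a finite covering.}

It is proper by Proposition~\ref{compact}. The points at which $U'\ne U$ form an open and closed subset $\cS'\subset\cS$, invariant under translations. The image of $\cS'$ is closed, and it is locally contained in a finite union of proper analytic subsets. If it were nonempty, Kronecker's theorem would give an orbit of $(S^1)^I$ inside it. This is impossible, because such an orbit is totally real of maximal dimension. So $\cS\to T_I$ is a proper local homeomorphism.

\medskip\noindent{\bf Step 4.} \emph{The map $\Psi(c,\varphi)=\varphi(0)$ is algebraic.}

A component $\tilde T$ of $\cS$ is a torus isogenous to $T_I$. The map $\Psi$ is holomorphic on it, with Laurent series $\sum_av_at^a$. Take a real one-parameter subgroup that is dense in the maximal compact subgroup of $\tilde T$, say with frequency vector $\nu$. The entire function $\sum v_ae^{i\langle a,\nu\rangle z}$ solves the equations of Theorem~\ref{real} for another admissible choice of $(\alpha_j)$. By Proposition~\ref{compact} it is of exponential type. By (E3), the numbers $\langle a,\nu\rangle$ with $v_a\ne0$ are bounded. Letting $\nu$ run through a basis, we see that only finitely many $v_a$ are nonzero.

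Finally, $\varphi(z)$ is the value of $\Psi$ at the translate of $(c,\varphi)$ by $z$. This gives the last assertion. \qed

\section{Proof of Theorem \ref{main} and some applications}

\subsection{Reduction of the proof}

Let $f$ be a Brody curve along which none of the products $\prod F_j^{a_j}$ of Theorem~\ref{main} is constant. Choose a lift $\varphi:\C\to V$ with $F_1(\varphi)=1$, and write $F_j(\varphi)=e^{d_jg_j}$ for $j\le n$, with $g_1=0$. Since $T_f(R)=O(R^2)$, the $g_j$ are polynomials of degree at most two. Their differences are nonconstant.

Each set $\{|\re(g_j-g_k)|\le C\}$, $j\ne k$, lies at bounded distance from a union of at most two lines. Outside these sets some index is dominant. By Lemma~\ref{normal}(b) and the Brody condition,
\begin{equation}\label{der}
|f'(z)|\le\frac C{1+\operatorname{dist}(z,\Gamma)}
\end{equation}
for a finite union of lines $\Gamma$. It follows that $T_f(R)=O(R)$. Thus $\varphi$ is of exponential type, and
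$$F_j(\varphi(z))=c_je^{d_j\lambda_jz},\qquad c_j\ne0\quad(j\le n).$$
The differences $\lambda_j-\lambda_1$, $j\ge2$, are linearly independent over $\Q$. We are free to rotate $z$, and to multiply $\varphi$ by $e^{\nu z}$, which adds $\nu$ to all the $\lambda_j$.

\medskip\noindent{\bf Claim}: \emph{$\varphi$ is an exponential polynomial.}\medskip

Let us first deduce the theorem. Fix real numbers $\alpha_1,\dots,\alpha_n$ independent over $\Q$, and form $\cS$ for $I=\{1,\dots,n\}$. By Theorem~\ref{real}, $\Psi(\cS)$ is constructible of dimension at most $n$. It is a cone by homogeneity. So the closure $Z$ of its image in $\bar X$ has dimension at most $n-1$.

Choose $\nu$ so that the $\lambda_j$ are independent over $\Q$. By the Claim,
$$\varphi(z)=\Phi(z,e^{\nu_1z},\dots,e^{\nu_lz}),$$
where the $\nu_k$ are independent over $\Q$ and $\Phi$ is regular on $\C\times(\C^*)^l$. The arguments of $\Phi$ are algebraically independent functions of $z$. So $F\circ\Phi$ is a translate of a surjective homomorphism onto $T_I$.

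A general coset of the identity component of its kernel is mapped by $\Phi$ into a hyperbolic curve, hence to a point. Therefore $\Phi$ factors through a torus isogenous to $T_I$. Through each point of this torus passes a lift of some $\gamma_c$, and composing this lift with $\Phi$ gives an element of $\cS$. So $\Phi$ takes values in $\Psi(\cS)$, and $f(\C)\subset Z$.

It remains to prove the Claim. If the $\lambda_j$ lie on a real line, we can normalize so that $\lambda_j=i\alpha_j$ with the $\alpha_j$ real and independent over $\Q$. The Claim is then part of Theorem~\ref{real}. So we assume from now on that the convex hull $\Pi$ of the $\lambda_j$ has interior points.

\subsection{The behaviour along the rays}

Call a ray from $0$ \emph{special} if $\max_j\re(\lambda_jz)$ is attained at least twice on it. There is one special ray for each edge of $\Pi$. Away from a bounded neighbourhood of these rays some index is dominant, so (\ref{der}) holds with $\Gamma$ equal to their union.

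Given a special ray, rotate it to $\R_+$, and let $I$ be the set of indices at which the maximum is attained. Multiply $\varphi$ by an exponential so that
$$\lambda_j=i\alpha_j\quad(j\in I),\qquad \re\lambda_j<0\quad(j\notin I),$$
with the $\alpha_j$ real and independent over $\Q$. We call this the \emph{adapted normalization}. Let $c\in T_I$ have the coordinates $c_j$, $j\in I$, and let $A$ be its orbit under $(S^1)^I$. Then $F(\varphi)-\gamma_c$ decays exponentially on every half-strip $\{x\ge0,\ |y|\le L\}$.

\begin{lemma}\label{ray}
In the adapted normalization, one of the following holds.
\begin{itemize}
\item[\rm(i)] There is $(c,\psi)\in\cS$ such that $\varphi-\psi\to0$ on every half-strip as $x\to\infty$.
\item[\rm(ii)] $f'\to0$ on every half-strip as $x\to\infty$.
\end{itemize}
\end{lemma}

\proof Let $x_k\to\infty$. Since $f$ is a Brody curve, a subsequence of $f(x_k+\cdot)$ converges locally uniformly to a curve $g$.

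If $g(\C)\not\subset D_j$ for some $j\in I$, then $g$ avoids $D_j$ by Hurwitz' theorem. So the maps $\varphi(x_k+\cdot)$ are locally bounded, and their limits belong to $\cS_A$. Otherwise $|\varphi(x_k+\cdot)|\to\infty$ locally uniformly. As $F(\varphi(x_k+\cdot))$ stays locally bounded, $g$ is then a base point.

By Proposition~\ref{compact}, the finite limit values of $|\varphi(x)|$ as $x\to\infty$ form a bounded set. By continuity, $|\varphi(x)|$ is therefore either bounded or tends to infinity. The second case gives (ii).

In the first case, the distance from $\varphi(x+\cdot)$ to the fibre of $\cS_A$ over $\gamma_c(x)$ tends to zero. The sheets of the finite covering $\cS_A\to A$ are uniformly separated. So for large $x$ the nearest point of that fibre is unique and varies continuously. By uniqueness of path lifting, it is the translate by $x$ of a fixed element $(c,\psi)$. \qed

In case (i) we call the ray $e$ \emph{active} and put $\sigma_e=\sigma(\psi)$.

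\begin{lemma}\label{polygon}
There is a convex polygon $P\supset K(\varphi)\cup\Pi$ with exactly one edge for each active ray $e$. This edge has length $\sigma_e$. In the normalization adapted to $e$, the polygon lies in $\{\re\zeta\le0\}$, the edge is $P\cap i\R$, and
$$\lev(\varphi-\psi)<0 .$$
\end{lemma}

\proof By (\ref{der}), $m_\varphi$ gives mass $O(t)$ to every disc of radius $t$. So the functions $R^{-1}\log|\varphi(Rz)|$, which are locally bounded by (\ref{low}), are equicontinuous. Let $u$ be a limit as $R\to\infty$. Then $h_\Pi\le u\le C|z|$.

Outside the half-strips of width $2L$ about the special rays, the mass of $m_\varphi$ in $B(0,R)$ is $O(R/L)$. Lemma~\ref{ray}, (\ref{growth}) and (\ref{tail}) therefore show that $\Delta u$ is the sum, over the active rays, of $\sigma_e$ times length measure on $e$.

So $\partial u$ is holomorphic off these rays and has constant jumps across them. Hence $\partial^2u$ extends holomorphically to $\C^*$. Cauchy's estimates give $\partial u=O(1)$ and $\partial^2u=O(1/|z|)$. The second bound gives $\partial^2u=a/z$, and the first forces $a=0$.

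Thus $u$ is piecewise linear, homogeneous and convex. It equals $h_P$ for a polygon $P\supset\Pi$ with the stated edges. In the adapted normalization $\log|\varphi|$ is bounded on $\R_+$, so $h_P(1)=0$.

Since $P$ has interior points, consecutive active rays make an angle less than $\pi$. Let $\lambda$ be the vertex of $P$ belonging to such a sector. Then $e^{-\lambda z}\varphi$ is bounded on both sides of the sector, hence inside it by the Phragm\'en--Lindel\"of theorem. So $K(\varphi)\subset P$.

Finally, put $\xi=\varphi-\psi$. By (E3), the exponents of $\psi$ belong to $K(\varphi)$, so $K(\xi)\subset P$. On each half-strip we have $\xi\to0$ and $dF(\psi)\xi=O(|\xi|^2)+O(e^{-\beta x})$ for some $\beta>0$. If $\lev\xi$ were zero, Proposition~\ref{edge} would give a segment of length $(1+2\kappa)\sigma_e$ inside an edge of length $\sigma_e$. \qed

\subsection{End of the proof}

Let $Q$ be the intersection of all closed half-planes to whose complements $\hat\varphi$ extends meromorphically. Two such extensions agree where both are defined, since the common domain is empty or is connected and unbounded. So $\hat\varphi$ is meromorphic outside $Q$, and $Q\subset K(\varphi)\subset P$. If $Q$ is empty, then $\hat\varphi$ is rational, and the Claim follows from (E1).

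Suppose $Q\ne\emptyset$. We show that for each active ray $e$, the face of $Q$ with the same outer normal as the corresponding edge of $P$ has length at least $(1+2\kappa)\sigma_e$. Summing over $e$ then gives
$$\operatorname{perimeter}(Q)\ge(1+2\kappa)\operatorname{perimeter}(P),$$
which is impossible for a convex subset of $P$.

We use the normalization adapted to $e$. It moves $P$ and $Q$ by the same rigid motion. Put
$$a=\max_{\zeta\in Q}\re\zeta,\qquad b=-\lev(\varphi-\psi)>0 .$$
Since $\hat\psi$ is rational, $a\le-b$.

Let $\xi$ be of exponential type, with $\hat\xi$ meromorphic on $\{\re\zeta>a\}$. Denote by $S(\xi)$ the compact set of points of the line $\{\re\zeta=a\}$ across which $\hat\xi$ does not extend meromorphically. It is empty for exponential polynomials and for functions of level less than $a$. By the definition of $Q$,
$$\emptyset\ne S(\varphi)\subset Q .$$

The transform $\hat\varphi$ has finitely many poles in $\{\re\zeta>a+b/2\}$. Let $\psi_1$ be the exponential polynomial whose transform is the sum of their principal parts, and put $\rho=\varphi-\psi_1$. Then $S(\rho)=S(\varphi)$, and
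$$\lev(\psi_1-\psi)\le-b,\qquad \lev\rho\le\min(-b,\ a+b/2).$$
Expand $F(\varphi)-F(\psi_1)-dF(\psi)\rho$ in the components of $\psi$, $\psi_1-\psi$ and $\rho$. Each term has one factor from $\rho$ and another from $\rho$ or $\psi_1-\psi$. The remaining factors have level at most zero. So this expression has level at most $a-b/2$. As $F(\varphi)$ and $F(\psi_1)$ are exponential polynomials, we get
\begin{equation}\label{S}
S(dF(\psi)\rho)=\emptyset .
\end{equation}

By Theorem~\ref{real}, $\psi$ is the restriction of a Laurent polynomial map $\Psi:\tilde T\to V_I$ to a lift of $\gamma_c$, and $F\circ\Psi$ is \'etale onto $T_I$. So $\Psi$ meets no critical point, and $dF(\Psi)$ has constant rank $N$ on $\tilde T$. Over the ring of Laurent polynomials, its kernel is therefore free of rank one, and its kernel and image are direct summands. Restricting to the curve gives identities
$$dF(\psi)\tau=0,\qquad \mathrm{Id}=\tau W+W'\,dF(\psi).$$
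Here $\tau\ne0$ is a column, $W$ a row and $W'$ a matrix, and all entries are finite sums of exponentials $e^{i\beta z}$ with $\beta\in\R$. Write $K(\tau)=[i\beta_1,i\beta_2]$. Proposition~\ref{edge} gives
$$\beta_2-\beta_1\ge(1+2\kappa)\sigma_e .$$

Put $\eta=W\rho$. By (\ref{S}) and (E1), $S(\tau\eta)=S(\rho)\ne\emptyset$. So $S(\eta)\neq\emptyset$. Let $a+it_1$ and $a+it_2$ be its lowest and highest points.

The transform of $\tau\eta$ is a finite sum of vertical shifts of $\hat\eta$ with nonzero vector coefficients. At $a+i(t_2+\beta_2)$, exactly one summand fails to extend meromorphically. The same is true at $a+i(t_1+\beta_1)$. Both points therefore belong to $S(\varphi)\subset Q$. Their distance is at least $(1+2\kappa)\sigma_e$, as required. This proves the Claim, and Theorem~\ref{main}. \qed

\subsection{Some applications}

\begin{cor}\label{pn}
Let $D\subset\Pj^n$, $n\ge2$, be a simple normal crossing hypersurface with at least $n$ components. Then all Brody curves in $\Pj^n\setminus D$ are algebraically degenerate if and only if $\deg D\ge n+2$.
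\end{cor}

\proof Let $\deg D\ge n+2$. Apply Theorem~\ref{main} if there are $n$ components, and Theorem~\ref{known} if there are more.

Now let $\deg D\le n+1$, and choose real $\beta_0,\dots,\beta_n$ independent over $\Q$. If $D$ consists of hyperplanes, we may take them to be coordinate hyperplanes, and we put $\varphi=(e^{i\beta_0z},\dots,e^{i\beta_nz})$.

Otherwise $D$ consists of $n-1$ hyperplanes and a quadric. In suitable coordinates these are $\{v_j=0\}$, $j\le n-2$, and $\{v_{n-1}v_n+q(v_0,\dots,v_{n-2})=0\}$. Put
$$\varphi_j=e^{i\beta_jz}\quad(j<n),\qquad \varphi_n=\bigl(e^{i\beta_nz}-q(\varphi_0,\dots,\varphi_{n-2})\bigr)/\varphi_{n-1}.$$
In both cases $[\varphi]$ avoids $D$ and is Zariski dense. We have $|\varphi'|\le C|\varphi|$ on each horizontal strip. Outside a wide strip the same bound holds, because one exponential dominates. So $[\varphi]$ is a Brody curve. \qed

In dimension three, Theorem~\ref{main} combines with the surface case of Theorem~\ref{known} to give the criterion for hyperbolicity predicted by Lang.

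\begin{cor}
Let $\bar X\subset\Pj^N$ be a smooth threefold, and let $D=D_1+D_2+D_3$ be a simple normal crossing sum of smooth hypersurface sections. Suppose that every closed subvariety of positive dimension of $X$, and of each open stratum of $D$, is of log general type. Then $X$ is complete hyperbolic and hyperbolically imbedded in $\bar X$.
\end{cor}

\proof Otherwise, Green's rescaling argument \cite{Gr} gives a nonconstant Brody curve in $X$ or in an open stratum of $D$. By Theorem~\ref{main}, its Zariski closure there has dimension one or two. This closure is of log general type. In dimension one this contradicts the uniformization theorem. In dimension two, lifting the curve to a log resolution contradicts Theorem~\ref{known}. \qed

\end{document}
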